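\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\epsilon}
\newcommand{\alg}{E_{\mathrm{alg}}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Sym}{\operatorname{Sym}}

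\begin{document}
\title{A logarithmic barrier for spherical spin glass dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how quickly Langevin dynamics can approach the algorithmic threshold of a spherical spin glass. Message passing comes within $O(1/n)$ of this energy in $n$ rounds. We prove that in every model with at least two interaction degrees, neither gradient flow nor simulated annealing with any bounded schedule converges to it faster than $(\log t)^{-2}$. This rate is optimal among continuous first-order trajectories, and the obstruction is absent in pure models. Consequently, if the energy relaxes by a power law, or if the dynamics has a zero-temperature aging limit of Cugliandolo--Kurchan type, then it stops strictly above the threshold. The key estimate is geometric: a first-order trajectory that stays within $\eps$ of the threshold needs length $\exp(c\eps^{-1/2})$ to move a macroscopic distance.
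\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the energy reached by local dynamics in a spherical spin glass, on time scales that do not grow with the dimension. We show that, unless the model is pure, the approach to the algorithmic threshold is at best logarithmic in time.

Write $\cS^N$ for the sphere of radius $\sqrt N$ in $\R^N$. Given $\gamma_2,\dots,\gamma_P\ge0$, not all zero, and i.i.d.\ standard Gaussians $J^{(p)}_{i_1,\dots,i_p}$, set
\begin{equation}\label{eq:H}
H=\sum_{p=2}^P\gamma_pH_p\,,\qquad H_p(X)=\frac1{N^{(p-1)/2}}\sum_{i_1,\dots,i_p=1}^NJ^{(p)}_{i_1,\dots,i_p}X_{i_1}\cdots X_{i_p}\,,\qquad \xi(q)=\sum_{p=2}^P\gamma_p^2q^p\,.
\end{equation}
The model is \emph{pure} if exactly one $\gamma_p$ is nonzero, and \emph{mixed} otherwise. We consider Langevin dynamics with a cooling schedule,
\begin{equation}\label{eq:langevin}
dX_t=\sqrt{2T_t}\,dB_t-\nabla H(X_t)\,dt\,,\qquad 0\le T_t\le\bar T\,.
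\end{equation}
Here $B_t$ is Brownian motion on $\cS^N$, the gradient is the spherical one, and $X_0\in\cS^N$ is independent of $H$. The temperature $T_t$ is any progressively measurable process, so it may depend on $H$ and on the past. The case $T_t\equiv0$ is gradient flow. The case $T_t\equiv1/\beta$ is, after a change of time unit, the dynamics studied by Ben Arous, Gheissari and Jagannath \cite{BAGJ}, who asked how low it brings the energy in order one time and what slows it down.

There is now a natural benchmark for that question. Let
\[
\alg=\int_0^1\sqrt{\xi''(q)}\,dq\,.
\]
Hessian descent and message passing reach energies arbitrarily close to $-\alg N$ \cite{Sub,AMS}, and no dimension-free Lipschitz algorithm goes lower \cite{HS1,HS2}. In pure models, low-temperature Langevin dynamics attains this benchmark \cite{Sel}. In mixed models its performance has remained unclear. We follow it through the energy gap and the overlap,
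\[
\Delta_N(t)=\alg+\frac{H(X_t)}N\,,\qquad C_N(s,t)=\frac{X_s\cdot X_t}N\,,
\]
and address the following questions.

\begin{question}[Approaching the threshold]
Can gradient flow, or annealing with a well-chosen schedule, drive the gap to zero at a polynomial rate?
\end{question}
\begin{question}[Moving near the threshold]
Once the gap is small, how long does the dynamics take to leave its current position, or to improve its energy?
\end{question}
\begin{question}[Stopping short]
Are power-law relaxation and aging compatible with reaching the threshold?
\end{question}
\begin{question}[Other dynamics]
What is the best rate available to a continuous first-order trajectory?
\end{question}

For every mixed model we obtain the following answers.
\begin{enumerate}
\item No. The gap cannot decay faster than $(\log t)^{-2}$.
\item While the gap is at most $\eps$, the dynamics is frozen for a time $\exp(c\eps^{-1/2})$.
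\item No. Either feature forces the limiting gap to be strictly positive.
\item The best rate is of order $(\log t)^{-2}$. In pure models it is polynomial.
\end{enumerate}

Our approach does not use the limiting dynamical equations. We split a configuration into \emph{levels}, according to the number of rounds of gradient evaluations needed to produce each part. To be close to the threshold, a configuration must be spread over many levels, so a trajectory that converges to the threshold must keep replacing its low levels. In a mixed model, however, each level of a near-optimal configuration is a sensitive function of the levels below it. Moving one level forces several moves of the levels above, and the cost multiplies.

\subsection{A logarithmic barrier}
Throughout, $c$ and $C$ denote positive constants that depend only on $\xi$ and $\bar T$. Our main result answers Question 1.

\begin{theorem}[Logarithmic barrier]\label{thm:main}
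Let $\xi$ be mixed. There are $c,s_0>0$ such that, for every schedule and every $s\ge s_0$,
\[
\lim_{N\to\infty}\prob\Big(\Delta_N(t)\le\frac{c}{(\log t)^2}\ \text{ for all }t\in[s,e^s]\Big)=0\,.
\]
\end{theorem}

\subsection{Answers to the remaining questions}
The next theorem answers Question 2.

\begin{theorem}[Freezing]\label{thm:freeze}
Let $\xi$ be mixed. There is $c>0$ such that the following holds for every schedule. Fix $\eta\in(0,1]$, $0<\eps\le c\eta^5$, and times
\[
1\le s<t\le s+\exp\big(c\,\eta^{3/2}\eps^{-1/2}\big)\,.
\]
With probability tending to one, if $\Delta_N(r)\le\eps$ for all $r\in[s,t]$, then
\[
C_N(s,t)\ge1-\eta\qquad\text{and}\qquad\Delta_N(t)\ge c/s\,.
\]
\end{theorem}

Along gradient flow the gap is nonincreasing, and the theorem becomes a bound on running times. For every small $\eps$, if time $s$ suffices to reach a gap of $\eps$, then a gap below $c/s$ takes time at least $\exp(c\eps^{-1/2})$.

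For Question 3 we pass to the limit $N\to\infty$. The laws of $(\Delta_N,C_N)$ are tight for locally uniform convergence (see Section~\ref{sec:proofs}).

\begin{corollary}[Stopping above the threshold]\label{cor:gap}
Let $\xi$ be mixed, and let $(\Delta,C)$ be any limit point in law of $(\Delta_N,C_N)$. Almost surely,
\[
\limsup_{t\to\infty}\,(\log t)^2\Delta(t)\ge c\,.
\]
Moreover, almost surely, if $\Delta(t)$ converges to $\Delta_\infty$ and either of the following holds, then $\Delta_\infty>0$.
\begin{enumerate}
\item \emph{(Power-law relaxation.)} $\Delta(t)-\Delta_\infty=O(t^{-\alpha})$ for some $\alpha>0$.
\item \emph{(Aging.)} There are an increasing homeomorphism $h$ of $[0,\infty)$ and a function $\cC\not\equiv1$ such that $C(h(r),h(r+\lambda))\to\cC(\lambda)$ as $r\to\infty$, locally uniformly in $\lambda\ge0$, and $1-\cC(\lambda)=O(\lambda^b)$ as $\lambda\to0$ for some $b>0$.
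\end{enumerate}
\end{corollary}

Simple aging, in which $C(s,t)$ is asymptotically a function of $t/s$, corresponds to $h(r)=e^r-1$.

To state the answer to Question 4, rescale to the unit ball by setting
\[
u_p(x)=-\gamma_pH_p(\sqrt Nx)/N\,,\qquad u=\textstyle\sum_pu_p\,,\qquad x_t=X_t/\sqrt N\,,
\]
so that $\Delta_N(t)=\alg-u(x_t)$. From now on $\nabla$ is the Euclidean gradient. Given a subspace $V_0\subset\R^N$ independent of $H$, define
\begin{equation}\label{eq:V}
V_{k+1}=V_k+\operatorname{span}\{\nabla u_p(x):x\in V_k,\ 2\le p\le P\}\,.
\end{equation}
Thus $V_k$ contains every vector that can be formed from $V_0$ in $k$ rounds of gradient evaluations and linear combinations, however the coefficients are chosen. The proof of Theorem~\ref{thm:main} applies to any $1$-Lipschitz curve $y$ in the unit ball with $y_t\in V_{n(t)}$, where $n(t)$ and $\dim V_0$ do not depend on $N$. One only has to replace $e^s$ by a time depending on $n(s)$. In this class the theorem is sharp, and it requires a mixed model.

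\begin{theorem}[Optimality of the rate]\label{thm:sharp}
Let $V_0$ be the span of $X_0$. There are a constant $C$ and a function $n(\cdot)$ such that the following holds for every $t_*$. With probability tending to one, there is a $1$-Lipschitz curve $(y_t)_{t\le t_*}$ in the unit ball, with $y_t\in V_{n(t)}$, such that
\[
\alg-u(y_t)\le\frac{C}{\log^2(2+t)}\qquad\text{for all }t\le t_*\,.
\]
If $\xi$ is pure, the right-hand side can be replaced by $C(1+t)^{-2}$.
\end{theorem}

The proof also shows that a gap of $O(1/n)$ is attained in $V_n$. An algorithm that may jump, such as message passing restarted with a smaller step, therefore converges at a polynomial rate in every model.

\begin{remark}[What is not proved]
We do not determine the limiting energy of gradient flow in mixed models. In particular, we do not decide whether the gap tends to zero logarithmically or stays positive. By Theorem~\ref{thm:sharp}, deciding this requires more information about the dynamics than we use. Theorem~\ref{thm:main} bounds the gap from below along a sequence of times, and not at every time. It therefore does not exclude that a schedule tuned to one fixed horizon does well at that horizon.
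\end{remark}

\subsection{Previous results}
The equations for the correlation and response were proposed in \cite{CHS,CK93} and proved in \cite{BADG}. Their long-time behavior was analyzed at high temperature in \cite{DGM}. The differential inequalities of \cite{BAGJ} guarantee an explicit fraction of the threshold energy from every starting point. Sellke \cite{Sel} proved that in pure models the threshold itself is reached in the low-temperature limit. For mixed models his bounds do not match, and the best limit on the attainable energy that he obtains at low temperature is the value $\alg$, valid for all Lipschitz algorithms. We know of no earlier theorem that separates gradient flow or annealing from message passing in a mixed spherical model. Numerical comparisons of message passing with Monte Carlo dynamics appear in \cite{AM}.

In physics, the long-time behavior of mixed models is debated. Numerical solutions of the dynamical equations show memory effects that pure models lack \cite{FFRT,FZ,LSD,CRT}. Lang, Citro, Leuzzi and Ricci-Tersenghi \cite{LCLR} recently derived a phase diagram for gradient flow in mixtures of two degrees, assuming ultrametricity and local equilibration as in \cite{CK94}. They predict a strictly positive gap when both degrees are at least $3$, and a vanishing gap in a full replica symmetry breaking region of the mixtures with a quadratic term. Theorem~\ref{thm:main} shows that in the latter region convergence, if it occurs, is no faster than $(\log t)^{-2}$. Corollary~\ref{cor:gap} proves a positive gap whenever an aging scale begins at overlap one, without assuming any relation between correlation and response.

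Several ingredients come from earlier work. Revealing the Hamiltonian along orthogonal increments is due to Subag \cite{Sub}. The points used for Theorem~\ref{thm:sharp}, and the Cauchy--Schwarz argument that bounds the energy by $\alg$, are the spherical versions of those in \cite{AMS}. Our levels correspond to depth in the tree expansions of iterative algorithms \cite{MW,JP}. The doubling of length from level to level is modelled on the exponential divergence of paths in hyperbolic spaces \cite{BH}, and is close in spirit to the hierarchically constrained dynamics of \cite{PSAA}. The new ingredients are the rigidity estimate of Lemma~\ref{lem:growth} and the multiscale argument of Section~\ref{sec:curves}.

\section{Outline and ideas of proofs}\label{sec:outline}

We first reduce the dynamics to a deterministic geometric problem. We then state the solution of that problem, Theorem~\ref{thm:key}, and deduce the results of the introduction other than Theorem~\ref{thm:sharp}.

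\subsection{Towers}
\begin{definition}\label{def:tower}
A \emph{tower} of height $n$ is a chain of subspaces $V_0\subset\dots\subset V_{n+1}$ of a Euclidean space, with orthogonal projections $P_k$ and $P_{-1}=0$, together with maps $g_k:V_k\to V_{k+1}\ominus V_k$ for $0\le k\le n$ such that
\begin{equation}\label{eq:tower}
g_k(x)\cdot g_k(y)=\xi'(x\cdot y)-\xi'(P_{k-1}x\cdot P_{k-1}y)\,.
\end{equation}
Let $\B$ be the closed unit ball of $V_n$. For $x\in\B$ we abbreviate $g_k(P_kx)$ to $g_k(x)$, and define the \emph{energy} and the \emph{deficit} by
\[
U(x)=\sum_{k=0}^nx\cdot g_k(x)\,,\qquad\cD(x)=\alg-U(x)\,.
\]
\end{definition}

The $k$th \emph{level} of $x$ is $x^{(k)}=(P_k-P_{k-1})x$. We write
\[
q_k=|P_kx|^2\,,\qquad a_k=|x^{(k)}|^2=q_k-q_{k-1}\,,
\]
and add the argument $x$ when needed. The following two propositions are proved in Section~\ref{sec:towers}. They hold for every $\xi$.

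\begin{proposition}\label{prop:tower}
Fix $n$, $d$ and $\zeta>0$. Let $V_0$ be independent of $H$ with $\dim V_0\le d$, and define $V_k$ by \eqref{eq:V}. With probability tending to one, there are maps $g_k$ that make $(V_k)$ a tower of height $n$ with $\sup_{\B}|u-U|\le\zeta$.
\end{proposition}

\begin{proposition}\label{prop:dyn}
There is $L=L(\xi,\bar T)\ge1$ such that the following holds for all $t_*,\zeta>0$. With probability tending to one, there is a tower in $\R^N$ such that the curve $y_t=P_nx_t$ satisfies, for all $r,t\le t_*$:
\begin{enumerate}
\item $|y_t-x_t|\le\zeta$ and $|\cD(y_t)-\Delta_N(t)|\le\zeta$;
\item $q_k(y_t)\ge1/2$ for some $k\le L(1+t)$;
\item $|y_t-y_r|^2\le|x_t-x_r|^2\le L|t-r|+\zeta$ whenever $|t-r|\le1$.
\end{enumerate}
\end{proposition}

\subsection{Near-optimal points and curves}
In this subsection $\xi$ is mixed, and constants depend only on $\xi$. In particular they do not depend on the tower or its height. When $q_k>0$, put
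\begin{equation}\label{eq:f}
b_k=\Big(\int_0^1\xi''(q_{k-1}+\tau a_k)\,d\tau\Big)^{1/2}\,,\qquad f_k=\frac{g_k(x)}{b_k}\,,\qquad\varrho_k=|x^{(k+1)}-f_k|\,.
\end{equation}
By \eqref{eq:tower}, $|f_k|^2=a_k$. The first lemma says that a near-optimal point has thin levels, each nearly determined by the levels below it.

\begin{lemma}\label{lem:deficit}
There is $c_1>0$ such that, for all $x\in\B$,
\[
\cD(x)\ge c_1\Big(1-|x|^2+\sum_{k\le n:\ q_k\ge1/4}(a_k^2+\varrho_k^2)\Big)\,.
\]
\end{lemma}

We will use two consequences. First,
\begin{equation}\label{eq:thin}
\cD(x)\le\eps\quad\Longrightarrow\quad|x|^2\ge1-C\eps\,,\quad\text{and}\quad a_k\le C\sqrt\eps\ \text{ whenever }q_k\ge1/4\,.
\end{equation}
Second, if $q_k\ge1/3$, then the levels $i\le k$ with $q_i\ge1/4$ have total mass $\sum a_i\ge1/12$. By Cauchy--Schwarz,
\begin{equation}\label{eq:height}
q_k(x)\ge1/3\quad\Longrightarrow\quad\cD(x)\ge\frac{c}{k+1}\,.
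\end{equation}
So a curve whose deficit tends to zero must eventually remove mass from its first $k$ levels, for every $k$. The next theorem shows that this is expensive.

For a continuous curve $y$ on an interval $I$, let $\cN_\eps(y;I)$ be the least number of consecutive closed intervals that cover $I$ and on each of which $y$ has diameter at most $\eps^{1/4}$.

\begin{theorem}\label{thm:key}
There are $c_0,K_0>0$, with $K_0c_0^{1/4}\le1/50$, such that the following holds. Let $0<\eta\le1/3$ and $0<\eps\le c_0\eta^5$. Let $y:[s,t]\to\B$ be continuous, with
\begin{equation}\label{eq:hyp}
\sup_{r\in[s,t]}\cD(y_r)\le\eps\qquad\text{and}\qquad\cN_\eps(y;[s,t])\le\exp\big(c_0\eta^{3/2}\eps^{-1/2}\big)\,.
\end{equation}
Then, for every $k$ with $1/3\le q_k(y_s)\le1-\eta$,
\begin{equation}\label{eq:frozen}
\sup_{r\in[s,t]}|P_k(y_r-y_s)|\le K_0(\eps/\eta)^{1/4}\le\eta/50\,.
\end{equation}
Moreover, $|y_t-y_s|\le4\sqrt\eta$.
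\end{theorem}

Here is the origin of the exponent. Suppose that $P_ky$ moves by a squared distance $\theta$. We will find a subinterval, of at most half the duration, on which $P_ly$ moves by the same amount, for some $l>k$. The mass between the levels $k$ and $l$ is $O(\theta)$, unless these levels carry a deficit of order $\theta^2$ per unit of mass. When $\theta\asymp\sqrt\eps$, the total deficit is too small to pay for most of the mass. The duration is then halved at least $c\eps^{-1/2}$ times before the top level is reached.

\subsection{Proofs of Theorems~\ref{thm:main}--\ref{thm:freeze} and Corollary~\ref{cor:gap}}\label{sec:proofs}
We work on the event of Proposition~\ref{prop:dyn}. By its third item, if $\eps\le1$ and $\zeta\le\sqrt\eps/2$, then
\begin{equation}\label{eq:cover}
\cN_\eps(y;[s,t])\le1+2L(t-s)\eps^{-1/2}\,.
\end{equation}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}}}]
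Take $t_*=e^s$ and $\zeta=c/s^2$, where $c$ is chosen below. Suppose that the event in the theorem occurs. Then $\cD(y_r)\le2c/\log^2r$ on $[s,e^s]$. Let $k$ be the first index with $q_k(y_s)\ge0.45$. Then $k\le L(1+s)$, and $q_k(y_s)\le0.55$ by \eqref{eq:thin} if $s$ is large.

Let $t_j=\min(s^{2^j},e^s)$. For those $j$ with $t_j<e^s$, let $\eps_j=2c/\log^2t_j=4^{-j}\eps_0$. For large $s$, \eqref{eq:cover} gives
\[
\cN_{\eps_j}(y;[t_j,t_{j+1}])\le t_j^3=\exp\big(3\sqrt{2c}\,\eps_j^{-1/2}\big)\,.
\]
Fix $c$ so small that $3\sqrt{2c}\le c_03^{-3/2}$. For large $s$, Theorem~\ref{thm:key} then applies on $[t_j,t_{j+1}]$ with $\eta=1/3$. As long as $q_k(y_{t_j})\in[1/3,2/3]$, it gives
\[
|P_k(y_{t_{j+1}}-y_{t_j})|\le K_0(3\eps_j)^{1/4}\,.
\]
These bounds sum to $O((\log s)^{-1/2})$, which is at most $0.01$ for large $s$. By induction, $q_k(y_{t_j})\in[0.43,0.57]$ for every $j$. Now \eqref{eq:height} shows that $\cD(y_{e^s})$ is at least a constant multiple of $1/s$. For large $s$ this contradicts $\cD(y_{e^s})\le2c/s^2$.
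\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:freeze}}}]
Let $\eta'=\eta/10$ and $t_*=t$, and take $\zeta$ sufficiently small in terms of $\eps$, $\eta$ and $s$. If $\Delta_N\le\eps$ on $[s,t]$, then $\cD(y_r)\le2\eps$ there. Put $Z=\eta^{3/2}\eps^{-1/2}$. Since $\eps\le c\eta^5$ and we may assume $c\le1$, we have $Z\ge\eps^{-1/5}\ge c^{-1/5}$. By \eqref{eq:cover},
\[
\cN_{2\eps}(y;[s,t])\le1+2LZ^{5/2}e^{cZ}\,.
\]
If $c$ is small, the hypotheses of Theorem~\ref{thm:key} therefore hold with parameters $(2\eps,\eta')$. Hence
\[
1-C_N(s,t)=\tfrac12|x_t-x_s|^2\le\tfrac12\big(4\sqrt{\eta'}+2\zeta\big)^2\le10\eta'=\eta\,.
\]
The hypotheses also hold with parameters $(2\eps,1/3)$. Let $k$ be the first index with $q_k(y_s)\ge0.45$. As above, $k\le L(1+s)$ and $q_k(y_s)\le0.55$, so $q_k(y_t)\ge1/3$ by \eqref{eq:frozen}. The bound on $\Delta_N(t)$ follows from \eqref{eq:height}, after decreasing $c$.
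\end{proof}

\begin{proof}[\textbf{\emph{Proof of Corollary~\ref{cor:gap}}}]
Tightness follows from the third item of Proposition~\ref{prop:dyn} and the bound \eqref{eq:sobolev} below. For an integer $s\ge s_0$, the event that $\Delta(t)<c/\log^2t$ throughout $[s,e^s]$ is open. By Theorem~\ref{thm:main} and the portmanteau lemma it has probability zero. This proves the first assertion, and case (1) follows from it.

For case (2), fix $\eta\le1/3$, $\eps\le c_0\eta^5/2$, and times $r_0<\dots<r_M$ with $M\le\exp(c_0\eta^{3/2}(2\eps)^{-1/2})$. Consider the open event
\begin{equation}\label{eq:event}
\Delta<\eps\text{ on }[r_0,r_M]\,,\qquad1-C<\tfrac14\sqrt\eps\text{ on each }[r_{i-1},r_i]^2\,,\qquad1-C(r_0,r_M)>10\eta\,.
\end{equation}
If it holds for $(\Delta_N,C_N)$, then $\cN_{2\eps}(y;[r_0,r_M])\le M$. As in the preceding proof, Theorem~\ref{thm:key} contradicts the last inequality in \eqref{eq:event}. So \eqref{eq:event} has probability zero in the limit. Almost surely it then fails for all rational choices of the parameters. Since its inequalities are strict, it also fails for all real choices of the times.

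Now suppose that (2) holds and $\Delta_\infty\le0$. Choose $\lambda_0$ and a rational $\eta\le1/3$ with $1-\cC(\lambda_0)>10\eta$. For small rational $\eps$, there is $M=O(\eps^{-1/(2b)})$ such that $1-\cC\le\sqrt\eps/8$ on $[0,\lambda_0/M]$. This $M$ is admissible if $\eps$ is small enough. Then \eqref{eq:event} holds with $r_i=h(r+i\lambda_0/M)$ for large $r$, a contradiction.
\end{proof}

\section{Towers generated by the disorder}\label{sec:towers}

In this section, sums over $p$ run over the degrees with $\gamma_p\ne0$. We have $u_p(x)=\gamma_pN^{-1/2}\langle W_p,x^{\otimes p}\rangle$, where $W_p$ is the symmetrization of $-J^{(p)}$. The collection $W=(W_p)$ is a standard Gaussian vector in $\T=\bigoplus_p\Sym^p\R^N$.

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:tower}}}]
The dimension of $V_k$ is bounded in terms of $d$, $k$ and $P$. Put $V_{-1}=\{0\}$, and let $\T_k\subset\T$ be spanned by the tensors $\Sym(v^{\otimes(p-1)}\otimes w)$ with $v\in V_{k-1}$ and $w\in\R^N$. Let $\cF_k$ be generated by $V_0$ and the projections of $W$ on $\T_1,\dots,\T_k$. These data determine each $\nabla u_p$ on $V_{k-1}$, and hence $V_k$ and $\T_{k+1}$. By induction, conditionally on $\cF_k$, the projection of $W$ on $\T_k^\perp$ is a standard Gaussian vector in that space. Note that a symmetrized product with two factors orthogonal to $V_{k-1}$ lies in $\T_k^\perp$.

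\emph{Energy increments.} For $x\in V_k$, the remainder
\[
u(x)-u(P_{k-1}x)-\nabla u(P_{k-1}x)\cdot x^{(k)}
\]
is the pairing of $N^{-1/2}W$ with a tensor in which every term has at least two factors $x^{(k)}$. For $|x|\le1$, this tensor has bounded norm and lies in $\T_k^\perp\cap\bigoplus_p\Sym^pV_k$. That space is $\cF_k$-measurable and has bounded dimension. So the remainder tends to zero in probability, uniformly over $|x|\le1$. Summing over $k$, and using $u(0)=0$ and $\nabla u(0)=0$, we get
\begin{equation}\label{eq:incr}
\sup_{x\in\B}\Big|u(x)-\sum_{k=0}^{n-1}x^{(k+1)}\cdot\nabla u(P_kx)\Big|\to0\quad\text{in probability.}
\end{equation}

\emph{Gradient increments.} Let $K_k=\bigoplus_p(\Sym^{p-1}V_k\ominus\Sym^{p-1}V_{k-1})$. For $x\in V_k$, define
\[
\Psi_k(x)=\Big(\sqrt p\,\gamma_p\big(x^{\otimes(p-1)}-(P_{k-1}x)^{\otimes(p-1)}\big)\Big)_p\in K_k\,.
\]
The inner product of $\Psi_k(x)$ and $\Psi_k(y)$ is the right-hand side of \eqref{eq:tower}. The map $\psi\otimes w\mapsto(\sqrt p\,\Sym(\psi_p\otimes w))_p$ is an isometry from $K_k\otimes V_k^\perp$ into $\T_k^\perp$. Define $A_k:K_k\to V_k^\perp$ by
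\[
(A_k\psi)\cdot w=N^{-1/2}\sum_p\sqrt p\,\langle W_p,\Sym(\psi_p\otimes w)\rangle\,.
\]
Conditionally on $\cF_k$, the entries of $A_k$ in orthonormal bases are i.i.d.\ centered Gaussians of variance $1/N$. Since $K_k$ has bounded dimension, $A_k^{\mathsf T}A_k-I\to0$ in probability. Tensor powers span $\Sym^{p-1}V_k$, so the range of $A_k$ lies in $V_{k+1}\ominus V_k$. Also, since $\nabla u(P_{k-1}x)\in V_k$,
\[
(I-P_k)\nabla u(x)=A_k\Psi_k(x)\qquad\text{for }x\in V_k\,.
\]
Set $g_k=A_k(A_k^{\mathsf T}A_k)^{-1/2}\Psi_k$. Then \eqref{eq:tower} holds exactly. On the unit ball of $V_k$, the difference between $g_k$ and $(I-P_k)\nabla u$ tends to zero uniformly, in probability. The claim follows from \eqref{eq:incr}.
\end{proof}

For the dynamics we use the bounds on Euclidean derivatives from \cite[Section 4]{BAGJ}. Applied to each $H_p$ and extended to the ball by homogeneity, they give $L_0=L_0(\xi)$ such that, with probability tending to one,
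\begin{equation}\label{eq:sobolev}
\sup_{|x|\le1}\big(|\nabla u(x)|+|\nabla^2u(x)|_{op}\big)\le L_0\,.
\end{equation}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:dyn}}}]
In It\^o form, driven by a Brownian motion $\beta_t$ in $\R^N$, equation \eqref{eq:langevin} reads
\begin{equation}\label{eq:ito}
x_t=x_0+\int_0^t\big(\nabla u(x_r)-\mu_rx_r\big)\,dr+w_t-M_t\,,
\end{equation}
where $\mu_r=x_r\cdot\nabla u(x_r)+T_r(N-1)/N$ and
\[
w_t=\int_0^t\sqrt{2T_r/N}\,d\beta_r\,,\qquad M_t=\int_0^t\sqrt{2T_r/N}\,x_r\,(x_r\cdot d\beta_r)\,.
\]
By Doob's inequality, $\E\sup_{t\le t_*}|M_t|^2\le8\bar Tt_*/N$.

The coordinates of $w$ are orthogonal martingales with the same quadratic variation. By the Dambis--Dubins--Schwarz theorem \cite[Chapter V]{RY}, possibly on an enlarged probability space, $w_t=N^{-1/2}\tilde\beta_{\alpha(t)}$ with $\alpha(t)=2\int_0^tT_r\,dr$. Here $\tilde\beta$ is a Brownian motion in $\R^N$ for the time-changed filtration, so it is independent of $(H,X_0)$. By the law of large numbers in $C([0,2\bar Tt_*]^2)$,
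\begin{equation}\label{eq:lln}
\sup_{\alpha,\alpha'\le2\bar Tt_*}\Big|N^{-1}|\tilde\beta_\alpha-\tilde\beta_{\alpha'}|^2-|\alpha-\alpha'|\Big|\to0\quad\text{in probability.}
\end{equation}
Item (3) follows from \eqref{eq:sobolev}, \eqref{eq:ito} and \eqref{eq:lln}.

Given $\delta>0$, let $V_0$ be spanned by $x_0$ and the vectors $\tilde\beta_{i\delta^2}$ with $i\delta^2\le2\bar Tt_*$. With probability tending to one, $|(I-P_0)w_t|+|M_t|\le2\delta$ for all $t\le t_*$. Let $z_k(t)=|(I-P_k)x_t|$ and $L_1=2L_0+\bar T$. Apply $I-P_{k+1}$ to \eqref{eq:ito}, and use $\nabla u(P_kx_r)\in V_{k+1}$ and $z_{k+1}\le z_k$. This gives
\[
z_{k+1}(t)\le2\delta+L_1\int_0^tz_k(r)\,dr\,.
\]
Since $z_0\le1$, induction yields
\[
z_k(t)\le2\delta e^{L_1t}+(L_1t)^k/k!\,.
\]
Choose $\delta$ small and $n$ large, in terms of $t_*$ and $\zeta$. Item (2) follows. Item (1) follows as well, using \eqref{eq:sobolev} and Proposition~\ref{prop:tower}.
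\end{proof}

\section{Rigidity of near-optimal points}\label{sec:rigidity}

In this section and the next, $\xi$ is mixed and we work in a fixed tower. Let
\[
\sigma=\sqrt{\xi''}\,,\qquad S(q)=\int_0^q\sigma\,,
\]
so that $\alg=S(1)$. Since $\xi$ contains a degree $p\ge3$, the functions $\sigma$, $\sigma'$ and $\xi'''$ are bounded above and below by positive constants on $[1/8,1]$.

\subsection{The deficit of one point}
\begin{proof}[\textbf{\emph{Proof of Lemma~\ref{lem:deficit}}}]
Write $\sigma_k=\sigma(q_k)$ and $g_k=g_k(x)$, and note that $a_{n+1}=0$. If $\sigma_k=0$, then $q_k=0$ and $g_k=0$. We omit such $k$ from the sums below. For the others,
\[
2\,x\cdot g_k=\sigma_ka_{k+1}+\frac{|g_k|^2}{\sigma_k}-\sigma_k\Big|x^{(k+1)}-\frac{g_k}{\sigma_k}\Big|^2\,.
\]
Since $\sigma$ is increasing, $\sum_k\sigma_ka_{k+1}\le S(|x|^2)$. By \eqref{eq:tower}, $|g_k|^2=\int_{q_{k-1}}^{q_k}\sigma^2$. Therefore
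\begin{equation}\label{eq:def}
\cD(x)\ge S(1)-S(|x|^2)+\frac12\sum_k\int_{q_{k-1}}^{q_k}\sigma\Big(1-\frac{\sigma}{\sigma_k}\Big)\,dq+\frac12\sum_k\sigma_k\Big|x^{(k+1)}-\frac{g_k}{\sigma_k}\Big|^2\,.
\end{equation}
All terms on the right are nonnegative. By convexity of $S$, the first difference is at least $S(1)(1-|x|^2)$.

Suppose that $q_k\ge1/4$. Restricting the $k$th integral to $[q_k-a_k/2,q_k]\subset[1/8,1]$ shows that it is at least $ca_k^2$. Moreover,
\[
|f_k-g_k/\sigma_k|=\sqrt{a_k}\,(1-b_k/\sigma_k)\le Ca_k^{3/2}\,,
\]
so $\varrho_k^2\le2|x^{(k+1)}-g_k/\sigma_k|^2+Ca_k^2$. The lemma follows from \eqref{eq:def}.
\end{proof}

\subsection{Two points}
The next inequality is the reason that mixed models behave differently from pure ones. In a pure model its middle term vanishes when $Q=\sqrt{qq'}$.

\begin{lemma}\label{lem:mixed}
Let $q,q'\in[1/4,1]$ and $Q\le\sqrt{qq'}$, and suppose that $D=q+q'-2Q$ is at most $1/4$. Then
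\[
cD\le1-\frac{\xi''(Q)}{\sigma(q)\sigma(q')}\le CD\,.
\]
\end{lemma}

\begin{proof}
Let $\bar q=\sqrt{qq'}$. Then $D=(\sqrt q-\sqrt{q'})^2+2(\bar q-Q)$ and $Q\ge1/8$. The difference $\xi''(\bar q)-\xi''(Q)$ is comparable to $\bar q-Q$. Writing $\xi''(q)=\sum_i\kappa_iq^i$, Lagrange's identity gives
\[
\xi''(q)\xi''(q')-\xi''(\bar q)^2=\sum_{i<j}\kappa_i\kappa_j(qq')^i\big(q^{(j-i)/2}-(q')^{(j-i)/2}\big)^2\,.
\]
At least two of the $\kappa_i$ are positive, so $\sigma(q)\sigma(q')-\xi''(\bar q)$ is comparable to $(\sqrt q-\sqrt{q'})^2$. Adding the two estimates proves the claim.
\end{proof}

For $0\le j\le l\le n$ with $q_j(x)\ge1/4$, define the \emph{local deficit}
\[
\cE_{j,l}(x)=\sum_{k=j+1}^l(a_k^2+\varrho_k^2)\,.
\]
By Lemma~\ref{lem:deficit}, local deficits over disjoint ranges of levels sum to at most $\cD(x)/c_1$. We now show that if two points differ in their first $j$ levels and stay close over many further levels, then one of them has a large local deficit.

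\begin{lemma}\label{lem:growth}
There are $c_2,K_2>0$ such that the following holds. Let $x,y\in\B$ and $0\le j\le l\le n$, with $q_j(x),q_j(y)\ge1/4$. Put
\[
D=|P_j(x-y)|^2\,,\qquad m=q_l(x)-q_j(x)\,.
\]
If $0<\theta\le1/4$, $|P_l(x-y)|^2\le\theta$ and $Dm\ge K_2\theta^2$, then
\[
\cE_{j,l}(x)+\cE_{j,l}(y)\ge c_2\frac{D^2m^2}{\theta}\,.
\]
\end{lemma}

\begin{proof}
Primes denote quantities attached to $y$. Let $\cE=\cE_{j,l}(x)+\cE_{j,l}(y)$, and set
\[
Q_k=P_kx\cdot P_ky\,,\qquad d_k=|x^{(k)}-y^{(k)}|^2\,,\qquad e_k=|f_k-f_k'|^2\,.
\]
Note that $\sum_{k\le l}d_k\le\theta$ and $d_k\le2(a_k+a_k')$.

\emph{One level.} Fix $j<k\le l$. For $\tau\in[0,1]$, let $(q_\tau,q_\tau',Q_\tau)$ interpolate linearly between $(q_{k-1},q_{k-1}',Q_{k-1})$ and $(q_k,q_k',Q_k)$. By \eqref{eq:tower} and \eqref{eq:f},
\[
f_k\cdot f_k'=\lambda_k(Q_k-Q_{k-1})\,,\qquad\lambda_k=\frac1{b_kb_k'}\int_0^1\xi''(Q_\tau)\,d\tau\,.
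\]
A convex combination of Gram matrices is positive semidefinite, so $Q_\tau^2\le q_\tau q_\tau'$. Also $D\le q_\tau+q_\tau'-2Q_\tau\le\theta$. Hence Lemma~\ref{lem:mixed} applies for every $\tau$. Moreover,
\[
\big(1-C(a_k+a_k')\big)\,b_kb_k'\le\sigma(q_{k-1})\sigma(q_{k-1}')\le\int_0^1\sigma(q_\tau)\sigma(q_\tau')\,d\tau\le b_kb_k'\,,
\]
where the last step is Cauchy--Schwarz. We conclude that
\[
cD\le1-\lambda_k\le C(\theta+a_k+a_k')\,.
\]
Since $|f_k|^2=a_k$, $|f_k'|^2=a_k'$ and $2(Q_k-Q_{k-1})=a_k+a_k'-d_k$, this gives
\begin{equation}\label{eq:lower}
e_k-d_k=(1-\lambda_k)(a_k+a_k'-d_k)\ge cDa_k-C(\theta+a_k+a_k')d_k\,.
\end{equation}
On the other hand, by the triangle inequality,
\begin{equation}\label{eq:upper}
e_k\le\big(\sqrt{d_{k+1}}+\varrho_k+\varrho_k'\big)^2\,.
\end{equation}

\emph{Summing over levels.} Let $\omega_k=q_l-q_k$, which lies in $[0,m]$ and vanishes at $k=l$. All sums below run over $j<k\le l$. We have
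\[
\sum\omega_ka_k=\tfrac12\Big(m^2-\sum a_k^2\Big)\ge\tfrac12(m^2-\cE)\,.
\]
Multiplying \eqref{eq:lower} by $\omega_k$ and summing therefore gives
\[
\sum\omega_k(e_k-d_k)\ge cDm^2-C\cE-C\theta^2m\,.
\]
Summation by parts gives $\sum\omega_k(d_{k+1}-d_k)\le\sum a_kd_k\le C\cE$. By \eqref{eq:upper} and Cauchy--Schwarz,
\[
\sum\omega_k(e_k-d_k)\le C\cE+Cm\sqrt{\theta\cE}\,.
\]
Combining the two bounds,
\[
Dm^2\le C\big(\cE+m\sqrt{\theta\cE}+\theta^2m\big)\,.
\]
With $K_2=2C$, the last term can be absorbed into the left-hand side. Thus either $\cE\ge cDm^2$ or $\cE\ge cD^2m^2/\theta$. As $D\le\theta$, the second bound holds in both cases.
\end{proof}

\section{Proof of Theorem~\ref{thm:key}}\label{sec:curves}

Let $y$ be a continuous curve in $\B$. For a closed interval $J$, of length $|J|$, put
\[
\osc_k(J)=\max_{r,r'\in J}|P_k(y_r-y_{r'})|^2\,.
\]
This is nondecreasing in $k$ and $J$, and continuous in the endpoints of $J$.

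\subsection{One doubling}
It is important that the next lemma bounds the mass at \emph{every} time of the new interval. This is what allows the local deficits from successive steps to be charged to a single point.

\begin{lemma}\label{lem:step}
There is $K_3>0$ such that the following holds. Let $0<\theta\le1/4$ and $k\le n$. Suppose that $\osc_k(J)\ge\theta$ and that $q_k(y_r)\ge1/4$ for all $r\in J$. Then there are a closed interval $J'\subset J$ with $|J'|\le|J|/2$ and an index $l\in[k,n]$ such that:
\begin{enumerate}
\item either $l=n$ or $\osc_{l+1}(J')\ge\theta$;
\item $q_l(y_r)-q_k(y_r)\le K_3\big(\theta+\theta^{-2}\cE_{k,l}(y_r)\big)$ for all $r\in J'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta_i=64^{-i}\theta$, $\Gamma=64^2$ and $K=\max(K_2,4)$. We construct nested intervals $J_1\supset J_2\supset\cdots$ with $\osc_k(J_i)=\theta_i$. Given $J_i$, let $l_i$ be the largest $l\le n$ with $\osc_l(J_i)<\theta$, and let
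\[
m_i=\max_{r\in J_i}\big(q_{l_i}(y_r)-q_k(y_r)\big)\,.
\]
Then $k\le l_1\le l_2\le\cdots$. We also put $m_0=K\theta$.

One of the two halves of $J$ has $\osc_k\ge\theta/4$. Choose $J_1$ inside that half. We continue the construction as long as $m_i>\Gamma m_{i-1}$. Suppose that this has held up to the index $i\ge1$, so that $m_i\ge\Gamma^iK\theta$.

On $J_i$, the quantity $|(P_{l_i}-P_k)y_r|$ varies by at most $\sqrt\theta\le\sqrt{m_i}/2$. Hence $q_{l_i}(y_r)-q_k(y_r)\ge m_i/4$ for every $r\in J_i$. Suppose that $r,r'\in J_i$ satisfy $|P_k(y_r-y_{r'})|^2\ge\theta_i/16$. Since $(\theta_i/16)(m_i/4)\ge K_2\theta^2$, Lemma~\ref{lem:growth} gives
\[
\cE_{k,l_i}(y_r)+\cE_{k,l_i}(y_{r'})\ge\frac{c_2}{\theta}\Big(\frac{\theta_i}{16}\Big)^2\Big(\frac{m_i}4\Big)^2=\frac{c_2\theta\,\Gamma^{-i}m_i^2}{4096}\ge2\kappa\theta^2m_i\,,\qquad\kappa=\frac{c_2K}{8192}\,.
\]
Consequently, any two times in the set
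\[
A=\{r\in J_i:\cE_{k,l_i}(y_r)<\kappa\theta^2m_i\}
\]
satisfy $|P_k(y_r-y_{r'})|<\sqrt{\theta_i}/4$.

Pick $r_0\in A$, or any $r_0\in J_i$ if $A$ is empty. There is $r_1\in J_i$ with $|P_k(y_{r_1}-y_{r_0})|\ge\sqrt{\theta_i}/2$. By continuity, there is an interval $J_{i+1}$ between $r_0$ and $r_1$, having $r_1$ as an endpoint, with $\osc_k(J_{i+1})=\theta_i/64$. Every $r\in J_{i+1}$ satisfies $|P_k(y_r-y_{r_0})|\ge\frac38\sqrt{\theta_i}$, and so is not in $A$. Thus
\begin{equation}\label{eq:pay}
\cE_{k,l_i}(y_r)\ge\kappa\theta^2m_i\qquad\text{for all }r\in J_{i+1}\,.
\end{equation}

Since the $m_i$ with $i\ge1$ are at most $1$, there is a first $i\ge0$ with $m_{i+1}\le\Gamma m_i$. Take $J'=J_{i+1}$ and $l=l_{i+1}$. Item (1) holds by the definition of $l_{i+1}$. If $i=0$, then $m_1\le\Gamma K\theta$. If $i\ge1$, then \eqref{eq:pay} and $l_i\le l$ give $m_{i+1}\le\Gamma\kappa^{-1}\theta^{-2}\cE_{k,l}(y_r)$ on $J'$. This proves item (2).
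\end{proof}

\subsection{Iteration}
\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:key}}}]
Let $\theta=K_0^2\sqrt{\eps/\eta}$. We will first choose $K_0\ge2$ large, and then $c_0$ small. In particular we require $K_0c_0^{1/4}\le1/50$, so that $\sqrt\theta\le\eta/50$.

Let $M=\cN_\eps(y;[s,t])$. After a change of parametrization, we may assume that $[s,t]$ consists of $M$ intervals of unit length, on each of which $y$ has diameter at most $\eps^{1/4}$. Then
\begin{equation}\label{eq:short}
\osc_n(J)\le4\sqrt\eps<\theta\qquad\text{whenever }|J|\le1\,.
\end{equation}

Suppose that \eqref{eq:frozen} fails. Then there is an interval $I=[s,t']$ with $\osc_k(I)=\theta$. For every $r\in I$, the value $q_k(y_r)$ is within $2\sqrt\theta$ of $q_k(y_s)$. By \eqref{eq:thin}, if $c_0$ is small, then
\begin{equation}\label{eq:room}
q_k(y_r)\ge1/4\qquad\text{and}\qquad|y_r|^2-q_k(y_r)\ge\eta/2\qquad\text{for all }r\in I\,.
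\end{equation}

Apply Lemma~\ref{lem:step} to the pair $(I,k)$, and obtain $(J',l)$. If $l<n$, apply it again to $(J',l+1)$, and continue. The index increases at every step, so after some number $\nu$ of steps we obtain $l=n$. Let $r$ be a time in the last interval. It belongs to all the earlier intervals as well.

The ranges of levels in item (2) of Lemma~\ref{lem:step} are disjoint. The corresponding local deficits of $y_r$ therefore sum to at most $\eps/c_1$. Between two consecutive ranges exactly one level is skipped, and by \eqref{eq:thin} its mass is at most $C\sqrt\eps\le C\theta$. Summing over the steps and using \eqref{eq:room},
\[
\frac\eta2\le|y_r|^2-q_k(y_r)\le C\Big(\nu\theta+\frac\eps{\theta^2}\Big)=C\nu\theta+\frac{C\eta}{K_0^4}\,,
\]
where $C$ does not depend on $K_0$. Fix $K_0$ with $K_0^4\ge4C$. Then
\[
\nu\ge\frac{\eta}{4C\theta}=\frac{\eta^{3/2}\eps^{-1/2}}{4CK_0^2}\,.
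\]

The interval to which the lemma is applied at step $\nu$ has length at most $2^{1-\nu}M$, and has $\osc_n\ge\theta$. By \eqref{eq:short}, $M>2^{\nu-1}$. Since $\eta^{3/2}\eps^{-1/2}\ge c_0^{-1/2}$, this contradicts \eqref{eq:hyp} when $c_0$ is small. We have proved \eqref{eq:frozen}.

For the last assertion, let $k$ be the first index with $q_k(y_s)\ge1-2\eta$. If $c_0$ is small, \eqref{eq:thin} shows that it exists and that $q_k(y_s)\le1-\eta$. By \eqref{eq:frozen}, $q_k(y_t)\ge1-3\eta$. Hence
\[
|y_t-y_s|\le|P_k(y_t-y_s)|+|(I-P_k)y_s|+|(I-P_k)y_t|\le\frac\eta{50}+\sqrt{2\eta}+\sqrt{3\eta}\le4\sqrt\eta\,,
\]
where $I$ now denotes the identity.
\end{proof}

\section{A curve with the optimal rate}\label{sec:sharp}

We now prove Theorem~\ref{thm:sharp}. Here $\xi$ is arbitrary, and $\sigma$ and $S$ are as in Section~\ref{sec:rigidity}. By Proposition~\ref{prop:tower}, it suffices to construct the curve in a tower of sufficiently large fixed height, with $\cD$ in place of $\alg-u$.

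For $n\ge1$ and $0<a\le1/n$, define $x_{n,a}=\sum_{k<n}x^{(k)}$ recursively by
\[
x^{(0)}=\sqrt a\,x_0\,,\qquad x^{(k+1)}=\sqrt a\,\frac{g_k(x^{(0)}+\dots+x^{(k)})}{\sqrt{G_k(a)}}\,,\qquad G_k(a)=\xi'((k+1)a)-\xi'(ka)\,.
\]
By \eqref{eq:tower}, each of these levels has mass $a$. By Cauchy--Schwarz, $\sqrt{aG_k(a)}\ge S((k+1)a)-S(ka)$. Hence $U(x_{n,a})\ge S((n-1)a)$, and
\begin{equation}\label{eq:amp}
\cD(x_{n,a})\le C/n\qquad\text{for }\tfrac1{n+1}\le a\le\tfrac1n\,.
\end{equation}

\begin{lemma}\label{lem:lip}
For $a,a'\in[\frac1{n+1},\frac1n]$, we have $|x_{n,a}-x_{n,a'}|\le e^{C\sqrt n}\,|\log(a/a')|$.
\end{lemma}

\begin{proof}
Assume $a\ne a'$. Put $\bar a=\sqrt{aa'}$, $\ell=\frac12\log(a/a')$ and $\bar q_k=(k+1)\bar a$. For $k<n$ let $Q_k=P_kx_{n,a}\cdot P_kx_{n,a'}$, and put $Q_{-1}=0$. Then $Q_0=\bar a$ and
\[
Q_{k+1}-Q_k=\bar a\,\frac{\xi'(Q_k)-\xi'(Q_{k-1})}{\sqrt{G_k(a)G_k(a')}}\in[0,\bar a]\,.
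\]
So $v_k=\bar q_k-Q_k$ is nondecreasing, with $v_0=0$. The polynomial $G_k$ has nonnegative coefficients and degree less than $P$. Hence
\[
\sqrt{G_k(a)G_k(a')}\le\tfrac12\big(G_k(a)+G_k(a')\big)\le G_k(\bar a)\cosh(P\ell)\,.
\]
Since $0\le\xi'(Q_k)-\xi'(Q_{k-1})\le G_k(\bar a)$, it follows that
\begin{equation}\label{eq:v}
v_{k+1}-v_k\le\bar a\,\frac{G_k(\bar a)-\xi'(Q_k)+\xi'(Q_{k-1})}{G_k(\bar a)}+C\ell^2\bar a\,.
\end{equation}
For $k=0$ the fraction vanishes.

Let $k\ge1$. Both partial derivatives of $(q,\delta)\mapsto\xi'(q+\delta)-\xi'(q)$ are nondecreasing in $q,\delta\ge0$. The numerator in \eqref{eq:v} is therefore at most
\[
\xi''(\bar q_{k-1})(v_k-v_{k-1})+\big(\xi''(\bar q_k)-\xi''(\bar q_{k-1})\big)v_k\,.
\]
Also $G_k(\bar a)\ge\bar a\,\xi''(\bar q_{k-1})$, $\xi''(\bar q_k)\le(1+1/k)^P\xi''(\bar q_{k-1})$ and $\bar a\le1/k$. Thus $\tilde v_k=v_k+\ell^2$ satisfies
\[
\tilde v_{k+1}-\tilde v_k\le\tilde v_k-\tilde v_{k-1}+C\tilde v_k/k\,.
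\]
The ratios $\phi_k=(\tilde v_k-\tilde v_{k-1})/\tilde v_{k-1}$ then obey $\phi_1\le C$ and $\phi_{k+1}\le\phi_k/(1+\phi_k)+C/k$. For a large enough constant $R$,
\[
\frac R{\sqrt{k+1}}-\frac R{\sqrt k+R}\ge\frac{R(R-1)}{\sqrt2\,(R+1)k}\ge\frac Ck\,,
\]
so $\phi_k\le R/\sqrt k$ by induction. Hence $v_{n-1}\le\ell^2e^{2R\sqrt n}$. The lemma follows, because $|x_{n,a}-x_{n,a'}|^2=n(\sqrt a-\sqrt{a'})^2+2v_{n-1}$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:sharp}}}]
The curve consists of stages $n=1,2,\dots$. In stage $n$, first follow $x_{n,a}$ as $a$ decreases from $1/n$ to $1/(n+1)$. Then move along the segment from $x_{n,1/(n+1)}$ to $x_{n+1,1/(n+1)}$. This segment has length $(n+1)^{-1/2}$, and $U$ increases along it. By \eqref{eq:amp}, the deficit is at most $C/n$ throughout the stage, and the curve lies in $V_n$.

By Lemma~\ref{lem:lip}, stage $n$ can be traversed in time $e^{C\sqrt n}$ at speed at most one. With this timing, $\log(2+t)\le C\sqrt n$ during stage $n$. This gives the first bound.

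If $\xi$ is pure, homogeneity in \eqref{eq:tower} gives $x_{n,a}=\sqrt{a/a'}\,x_{n,a'}$. Stage $n$ can then be traversed in time $2/\sqrt n$, so that $t\le4\sqrt n$ during that stage. This gives the second bound.
\end{proof}

\end{document}
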